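\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[2]{\par\vspace{8pt}\noindent\textbf{Step #1.} #2\par}

\begin{document}
\title[Boundary regularity in every dimension]{Boundary regularity of stable solutions of semilinear elliptic equations with nondecreasing nonlinearities in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable solutions of $-\Delta u=f(u)$ with zero Dirichlet data, assuming only that $f$ is nonnegative and nondecreasing. In dimensions $N\ge10$ such solutions can develop singularities.

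We prove that this never happens near the boundary. In every dimension, $u$ and $\Delta u$ are bounded in a neighborhood of the boundary by the $L^1$ norm of $u$. The neighborhood and the constant depend only on the $C^1$ character of the domain. No convexity is required of $f$ or of the domain. It follows that the extremal solution of the Gelfand problem in a $C^1$ domain $\Omega$ is classical outside a compact subset of $\Omega$, which is empty if $N\le9$ and has Hausdorff dimension at most $N-4$ otherwise. The proof replaces the moving planes method by a localized symmetrization identity, which is combined with an $\eps$-regularity theorem for almost monotone solutions.
\end{abstract}
\keywords{Semilinear elliptic equation, Stable solution, Extremal solution, Boundary regularity, Singular set}
\subjclass[2020]{35J61, 35B65, 35B45, 35B35}
\maketitle
\raggedbottom

\section{Introduction}
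Let $\Omega\subset\R^N$, $N\ge2$, be a bounded domain, and suppose that
\begin{equation}\label{hyp}
f>0\text{ is nondecreasing and locally Lipschitz on }[0,\infty),\quad \lim_{t\to\infty}\frac{f(t)}t=\infty .
\end{equation}
For $\lambda>0$, the Gelfand problem is
\begin{equation}\label{gelfand}
-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
There is $\lambda^*\in(0,\infty)$ such that \eqref{gelfand} has a minimal classical solution $u_\lambda$ if $\lambda<\lambda^*$ and no classical solution if $\lambda>\lambda^*$. The increasing limit $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is the extremal solution (see \cite{BV,Dup}). Minimal solutions are stable. Here a solution of $-\Delta u=f(u)$ with $f\in C^1$ is called stable in $\Omega$ when
\[
\int_\Omega f'(u)\xi^2\,dx\le\int_\Omega|\nabla\xi|^2\,dx\qquad\text{for all }\xi\in C_c^\infty(\Omega).
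\]

For $f(u)=e^u$, the extremal solution is bounded if $N\le9$ \cite{CR} and is singular in a ball if $N\ge10$ \cite{JL}. Brezis \cite{B} asked what happens for general nonlinearities. After work in low dimensions \cite{Ned,C10,Vil}, Cabr\'e, Figalli, Ros-Oton, and Serra obtained the following interior estimates.

\begin{theorem}[{see \cite[Theorem 1.2]{CFRS}}]\label{cfrs}
Let $f\in C^1(\R)$ be nonnegative and let $u\in C^2(B_1)$ be a stable solution of $-\Delta u=f(u)$ in $B_1$. Then $\|\nabla u\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)}$ with $C=C(N)$. If $N\le9$, then also $\|u\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.
\end{theorem}

The hypothesis $f\ge 0$ was recently removed from the interior H\"older theory by Huang, Zhou, and Zou \cite{HZZ}.

Less is known near the boundary. In a convex domain, the moving planes method bounds every positive solution there, in all dimensions \cite{FLN}. In a nonconvex domain, positive solutions may concentrate along the boundary \cite{PMP}. Cabr\'e \cite[Open Problem 2]{C17} asked whether \emph{stable} solutions in nonconvex domains satisfy boundary estimates for $N\ge3$, either for all nonnegative nonlinearities or for a large class of them. For $N\le9$ and $f$ nonnegative, nondecreasing, and convex, this was proved in \cite{CFRS} for $C^3$ domains. A quantitative proof is given in \cite{C22}, and Erneta \cite{Ern} treated $C^{1,1}$ domains. Kumagai \cite{K} weakened the convexity of $f$ to the convexity of some power $f^m$, still for $N\le9$.

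We show that at the boundary one needs neither a convexity assumption nor a restriction on the dimension. Call a bounded domain $\Omega$ \emph{$(\eps,r)$-flat} if, in suitable orthonormal coordinates $x=(x',x_N)$ centered at any given boundary point,
\[
\Omega\cap B_{20r}=\{x_N>\varphi(x')\}\cap B_{20r},\qquad \varphi\in C^2(\R^{N-1}),\quad |\nabla\varphi|\le\eps .
\]
No bound on $D^2\varphi$ is imposed. Every bounded $C^2$ domain is $(\eps,r)$-flat for small $r$. Our main result is the following.

\begin{theorem}\label{main}
For every $N\ge2$ there are positive constants $\eps_N$, $c$, and $C$, depending only on $N$, with the following property. Let $\Omega\subset\R^N$ be $(\eps_N,r)$-flat and let $f\in C^1([0,\infty))$ be nonnegative and nondecreasing. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a nonnegative stable solution of $-\Delta u=f(u)$ in $\Omega$ with $u=0$ on $\partial\Omega$. Then
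\[
u+r^2|\Delta u|\le \frac{C}{r^{N}}\int_{\Omega\cap\{\dist(\cdot,\partial\Omega)>r/2\}}u\,dx
\qquad\text{in }\Omega\cap\{\dist(\cdot,\partial\Omega)<cr\}.
\]
\end{theorem}

The result is local, and it comes with the monotonicity of $u$ along a cone of inward directions (Theorem \ref{local}). For the Gelfand problem it leads to the next theorem.

\begin{theorem}\label{extremal}
Let $N\ge2$, let $\Omega\subset\R^N$ be a bounded domain of class $C^1$, and assume \eqref{hyp}. Then $u^*$ is bounded near $\partial\Omega$ and $f(u^*)\in L^2(\Omega)$. The set $\Sigma=\{u^*=\infty\}$ is a compact subset of $\Omega$, and $u^*\in C^2(\Omega\setminus\Sigma)$. If $N\le9$, then $\Sigma=\emptyset$ and $u^*\in L^\infty(\Omega)$. If $N\ge10$, the Hausdorff dimension of $\Sigma$ is at most $N-4$.
\end{theorem}

The case $N\le9$ contains the main theorem of \cite{K}. For convex $f$, Figalli and Franceschini \cite{FF} proved an interior partial regularity theorem with dimension bounds that depend on $f$ and are sharp for the model nonlinearities. We also obtain a Liouville theorem with no growth condition.

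\begin{corollary}\label{liouville}
Let $N\ge2$ and let $f\in C^1([0,\infty))$ be nonnegative and nondecreasing. Every nonnegative stable solution $u\in C^2(\R^N_+)\cap C(\overline{\R^N_+})$ of $-\Delta u=f(u)$ that vanishes on $\partial\R^N_+$ is a multiple of $x_N$.
\end{corollary}

Related half-space theorems hold for $N\le9$ under a growth condition \cite{CFRS,K}, for bounded solutions when $N\le11$ \cite{DF}, and for monotone solutions when $f$ is convex \cite{DSS}. Our proof uses $f'\ge0$, so it does not settle Cabr\'e's question for nonmonotone $f$. We do not claim that the bound $N-4$ is optimal.

We now describe the proof. The aim is to show that $v=(\partial_Nu)_-$ vanishes near the boundary. Stability attaches to $v$ an energy density $|\D v|^2$, and Section \ref{sec2} shows that $v=0$ in any boundary box around which this energy is small. In Section \ref{sec3} we pair the two endpoints of each vertical chord of a superlevel set of $u$. A conservation law then shows that the part of $\{v>0\}$ close to the boundary can be cut off from the rest at a small cost in weighted perimeter. In Section \ref{sec4} we use this cut in the stability inequality. The energy of $v$ in a boundary layer then decays like a high power of its width, and Section \ref{sec2} applies.

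The identity in Section \ref{sec3} is a localized, infinitesimal form of Brock's continuous Steiner symmetrization \cite{Bro}. Section \ref{sec2} uses a variant of the Sternberg--Zumbrun inequality \cite{SZ} and the method of \cite{CFRS} for higher integrability of the gradient. The De Giorgi iteration on the tilt of the level sets is analogous to Bellettini's proof \cite{Bel} of the Schoen--Simon theorem \cite{SS}.

\section{A monotonicity criterion for stable solutions with nondecreasing nonlinearities}\label{sec2}
Let $\varphi\in C^2(\R^{N-1})$ satisfy $\varphi(0)=0$ and $|\nabla\varphi|\le\eps\le1/10$. We write
\[
d(x):=x_N-\varphi(x'),\qquad Q_r(z):=\{|x'-z|<r,\ 0<d<r\},\qquad Q_r:=Q_r(0).
\]
In Sections \ref{sec2} and \ref{sec3}, the constants $c$, $C$, and $K$ depend only on $N$. In particular, they do not depend on $\eps$.

\begin{definition}
A function $u\in C^2(Q_{10})\cap C(\overline{Q_{10}})$ is admissible if it vanishes on $\{d=0\}$ and is a positive stable solution of $-\Delta u=f(u)$ in $Q_{10}$ for some nonnegative nondecreasing $f\in C^1([0,\infty))$.
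\end{definition}

Positive multiples of admissible functions are admissible. So is the restriction to any $Q_{10r}(z)\subset Q_{10}$, after translation and dilation.

Let $u$ be admissible, and put $u_i:=\partial_iu$, $V:=f'(u)\ge0$, and
\[
v:=\max\{-u_N,0\}.
\]
Then $u\in W^{3,p}_{\rm loc}(Q_{10})$ for all $p<\infty$, and $\Delta u_i+Vu_i=0$. Moreover, $u$ is locally $W^{2,p}$ and $C^1$ up to $\{d=0,\ |x'|<10\}$. By Hopf's lemma,
\begin{equation}\label{hopf}
u_N\ge\tfrac34|\nabla u|>0\qquad\text{on }\{d=0,\ |x'|<10\}.
\end{equation}

We recall the weak Harnack inequality: a nonnegative superharmonic function $w\in C^2(B_{2\ell})$ satisfies
\begin{equation}\label{wh}
\ell^{-N}\int_{B_\ell}\big(w+\ell|\nabla w|+\ell^2|\Delta w|\big)\,dx\le C\inf_{B_\ell}w .
\end{equation}
Let $M_r(z)$ be the infimum of $u$ over the ball of radius $r/8$ centered at $(z,\varphi(z)+r)$, and let $M:=M_1(0)$. Applying \eqref{wh} along a chain of balls, we get
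\begin{equation}\label{chain}
cr^KM\le M_r(z)\le Cr^{-K}M\qquad\text{for }|z|\le5,\ 0<r\le5 .
\end{equation}

By stability, there is a positive solution $\Phi\in W^{2,p}_{\rm loc}(Q_{10})$ of $\Delta\Phi+V\Phi=0$ (see \cite{FS}). We fix any such $\Phi$ and define
\[
Y:=\nabla\log\Phi,\qquad \D\xi:=\nabla\xi-\xi Y .
\]
Since $\dv Y=-V-|Y|^2$, we have
\begin{equation}\label{gs}
\int\D\xi\cdot\D\psi\,dx=\int(\nabla\xi\cdot\nabla\psi-V\xi\psi)\,dx
\end{equation}
for $\xi,\psi\in H^1_{\rm loc}(Q_{10})$, one of which has compact support. Taking $(\xi,\psi)=(u_i,u_i\eta^2)$ and $(\xi,\psi)=(u_N,v\eta^2)$, and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{cac}
\int|\D u_i|^2\eta^2\le4\int u_i^2|\nabla\eta|^2,\qquad \int|\D v|^2\eta^2\le4\int v^2|\nabla\eta|^2
\end{equation}
for bounded $\eta\in H^1$ with compact support. By \eqref{hopf}, in the second inequality $\eta$ need not vanish on $\{d=0\}$.

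We begin with an interior estimate.

\begin{proposition}\label{H2}
Let $f\in C^1([0,\infty))$ be nonnegative and nondecreasing, and let $u\in C^2(B_1)$ be a nonnegative stable solution of $-\Delta u=f(u)$. Then $\|u\|_{H^2(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.
\end{proposition}
\begin{proof}
Define $Y$ and $\D$ in $B_1$ as above. Let $F(t)=\int_0^tf$, so that $0\le F(t)\le tf(t)$. The trace of the matrix with rows $\D u_i$ is $S=-f(u)-\nabla u\cdot Y$. For $\eta\in C_c^\infty(B_1)$,
\begin{align*}
\int\big(f(u)^2+f(u)S\big)\eta^2&=-\int\eta^2\,Y\cdot\nabla F(u)\\
&=\int F(u)\big(2\eta Y\cdot\nabla\eta-(V+|Y|^2)\eta^2\big)\le\int F(u)|\nabla\eta|^2 .
\end{align*}
Young's inequality and \eqref{cac} give
\[
\int f(u)^2\eta^2\le\int\big(4N|\nabla u|^2+2uf(u)\big)|\nabla\eta|^2 .
\]
Testing the equation with $u$ times a cut-off function bounds $\int uf(u)$ locally by the squared $H^1$ norm of $u$. The claim follows from Theorem \ref{cfrs}, a covering argument, and the interior $H^2$ estimate for the Laplacian.
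\end{proof}

The following proposition is the monotonicity criterion.

\begin{proposition}\label{crit}
There are $\theta_N,\delta\in(0,1)$, depending only on $N$, such that every admissible $u$ has the following properties.
\begin{enumerate}
\item[(i)] $\displaystyle\int_{Q_2}v^2+\int_{Q_1\cap\{d>1/6\}}|\nabla v|^2\le CM^2$.
\item[(ii)] If $\displaystyle\int_{Q_2}|\D v|^2\le\delta M^2$, then $u_N\ge\theta_N|\nabla u|$ in $Q_1$.
\item[(iii)] $\displaystyle\int_{Q_1}v^2+\int_{Q_1\cap\{d>1/6\}}|\nabla v|^2\le C\int_{Q_2}|\D v|^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assertion (iii) follows from (i) and (ii), because its left side vanishes unless $\int_{Q_2}|\D v|^2>\delta M^2$. We normalize $M=1$ and set
\[
g:=|\nabla u|,\qquad \kappa:=\frac N{N-1},\qquad T(\theta,r):=\{x\in Q_r:\ u_N<\theta g\}.
\]

\step{1}{A reverse H\"older inequality.}
We claim that for $\theta,\tau\in(0,1/2]$ and $1\le r<r'\le4$,
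\begin{equation}\label{rh}
\Big(\int_{T((1-\tau)\theta,r)}g^{2\kappa}\Big)^{1/\kappa}\le\frac{C}{\tau^3(r'-r)}\int_{T(\theta,r')}\big(g^2+\theta^{-2}v^2\big).
\end{equation}
On $\{g>0\}$ put $\nu=\nabla u/g$ and $\sigma=u_N/(\theta g)$. Define
\[
h(s):=\int_0^1(t-s)_+\,t(1-t)\,dt,\qquad \xi:=\int_0^1\Big(tg-\frac{u_N}\theta\Big)_+t(1-t)\,dt ,
\]
so that $\xi=gh(\sigma)$ on $\{g>0\}$. The function $h$ is convex and $C^2$. It satisfies $h\ge c\tau^3$ and $h-sh'\ge c\tau^2$ for $s\le1-\tau/2$, and $h''\ge c\tau$ on $[1-\tau,1-\tau/2]$.

On $\{g>0\}$ we have $(\Delta+V)g=g|\nabla\nu|^2$ and $(\Delta+V)(g\sigma)=0$. Hence
\[
(\Delta+V)\xi=P:=g\big[(h-\sigma h')|\nabla\nu|^2+h''|\nabla\sigma|^2\big]\ge0
\]
there. Set $P=0$ on $\{g=0\}$. Since $\xi$ is a convex, positively $1$-homogeneous function of $\nabla u$, mollifying this function and using Fatou's lemma gives $(\Delta+V)\xi\ge P$ in $Q_{10}$ in the sense of distributions.

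Let $\eta$ be a Lipschitz function on $Q_{10}$ with $0\le\eta\le1$, $\eta=1$ in $Q_r$, $\eta=0$ outside $Q_{r'}$, and $|\nabla\eta|\le C/(r'-r)$. By \eqref{hopf}, $\xi\eta$ has compact support in $Q_{10}$. We test the last inequality with $\xi\eta^2$ and use stability with $\xi\eta$. This yields $\int P\xi\eta^2\le\int\xi^2|\nabla\eta|^2$.

Let $\chi$ be equal to $1$ on $(-\infty,1-\tau]$, equal to $0$ on $[1-\tau/2,\infty)$, and affine in between. Since $\xi\le C(g+v/\theta)$, and $\xi=0$ where $u_N\ge\theta g$, we get
\begin{multline}\label{tilt}
\int_{\{g>0\}}g^2\big(\chi(\sigma)^2|\nabla\nu|^2+|\nabla\chi(\sigma)|^2\big)\eta^2\\
\le\frac{C}{\tau^6(r'-r)^2}\int_{T(\theta,r')}\big(g^2+\theta^{-2}v^2\big).
\end{multline}

The function $w=g\chi(\sigma)$, extended by $0$ to $\{g=0\}$, is locally Lipschitz. The equation and the symmetry of $D^2u$ give
\[
\nabla g=-f(u)\nu-g(\dv\nu)\nu+g(\nu\cdot\nabla)\nu .
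\]
Thus $\nabla w=-f(u)\chi(\sigma)\nu+R$ on $\{g>0\}$, where $|R|\le Cg\chi(\sigma)|\nabla\nu|+g|\nabla\chi(\sigma)|$. Testing the equation with $w\eta^2$, we find
\[
2\int f(u)w\eta^2=\int_{\{g>0\}}\nabla u\cdot\big(R\eta^2+2w\eta\nabla\eta\big).
\]
Since $f\ge0$, it follows that
\[
\int|\nabla(w^2\eta^2)|\le C\int_{T(\theta,r')}\big(g|R|\eta^2+g^2|\nabla\eta|\big).
\]
Now \eqref{rh} follows from \eqref{tilt} and the Sobolev inequality in $W^{1,1}(\R^N)$.

\step{2}{Proof of (i).}
Let $q=1/(2K+2)$. The layer $Q_4\cap\{2^{-j}\le d<2^{1-j}\}$ is covered by $C2^{j(N-1)}$ balls of the type used to define $M_r(z)$. By \eqref{wh} and \eqref{chain}, the integral of $g^q$ over each of them is at most $C2^{-jN}2^{j(K+1)q}$. Summing over the balls and over $j\ge-1$ gives $\int_{Q_4}g^q\le C$.

For $0\le t\le1$, let $y(t)$ be the integral of $g^2$ over $T((1+t)/4,3+t)$. It is a bounded function of $t$. We interpolate $L^2$ between $L^q$ and $L^{2\kappa}$ and use \eqref{rh} and Young's inequality. This gives
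\[
y(s)\le\tfrac12y(t)+C(t-s)^{-C}\qquad\text{for }0\le s<t\le1 .
\]
By the standard absorption lemma, $y(0)\le C$. Applying \eqref{rh} once more, we obtain
\begin{equation}\label{high}
\int_{T(1/8,2)}g^{2\kappa}\le C .
\end{equation}
In particular, $\int_{Q_2}v^2\le C$. The bound on $\nabla v$ follows from Proposition \ref{H2}, \eqref{wh}, and \eqref{chain}.

\step{3}{A measure estimate.}
We claim that there is $K_1=K_1(N)$ such that, for $1\le r\le2$ and every measurable $E\subset Q_r$,
\begin{equation}\label{meas}
c|E|^{K_1}\le\int_E(u_N)_++\Big(\int_{Q_r}|\D v|^2\Big)^{1/2}.
\end{equation}
Put $a=(u_N)_+=u_N+v\in H^1(Q_r)\cap C(\overline{Q_r})$. For $0\le\psi\in C_c^\infty(Q_r)$, \eqref{gs} and $V\ge0$ give $\|\D\psi\|_{L^2}\le\|\nabla\psi\|_{L^2}$ and
\[
\int\nabla a\cdot\nabla\psi=\int Va\psi+\int\D v\cdot\D\psi\ge-\|\D v\|_{L^2(Q_r)}\|\nabla\psi\|_{L^2}.
\]
By density, the resulting inequality holds for the solution $\psi\in H^1_0(Q_r)$ of $-\Delta\psi=1_E$. Let $H\ge0$ be the harmonic function in $Q_r$ with boundary values $a$. Then
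\begin{equation}\label{aH}
\int_E(a-H)=\int\nabla a\cdot\nabla\psi\ge-C\|\D v\|_{L^2(Q_r)} .
\end{equation}

It remains to bound $H$ from below. Let $G$ be the Green function of $Q_r$ with pole $x_0=e_N/2$, and let $S=\{d=0,\ |x'|<1/2\}$. By \eqref{chain} and the maximum principle, $u\ge cG$ in $Q_r\setminus B_{1/16}(x_0)$. By \eqref{hopf}, $a\ge c|\nabla G|$ on $S$. The domains $Q_r$ are uniformly Lipschitz, so the harmonic measure $\int_S|\nabla G|$ of $S$ is at least $c$. Therefore
\[
H(x_0)\ge\int_Sa|\nabla G|\ge c\int_S|\nabla G|^2\ge c\Big(\int_S|\nabla G|\Big)^2\ge c .
\]
Harnack's inequality along a chain of balls gives $H\ge c\,\dist(\cdot,\partial Q_r)^{K_1-1}$ for some $K_1=K_1(N)$. At least half of $E$ lies at distance at least $c|E|$ from $\partial Q_r$. Thus $\int_EH\ge c|E|^{K_1}$, and \eqref{aH} implies \eqref{meas}.

\step{4}{Proof of (ii).}
Let $\theta\le1/16$, and put $\alpha=1/(2NK_1)$ and
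\[
r_j=1+2^{-j},\qquad T_j=T(r_j\theta,r_j),\qquad y_j=\int_{T_j}g^2,\qquad\beta=\int_{Q_2}v^2 .
\]
We apply \eqref{meas} to $E=T_0$, on which $(u_N)_+\le2\theta g$, and to $E=Q_2\cap\{v>0\}$. With \eqref{high} and H\"older's inequality, this gives
\begin{equation}\label{start}
y_0\le C\big(\theta+\sqrt\delta\big)^{2\alpha},\qquad\beta\le C\delta^\alpha .
\end{equation}
By \eqref{cac}, $\int_{Q_{r_{j+1}}}|\D v|^2\le C4^jy_j$. Hence \eqref{meas} gives $|T_{j+1}|^{K_1}\le C2^jy_j^{1/2}$. By H\"older's inequality and \eqref{rh},
\[
y_{j+1}\le C^{j+1}y_j^\alpha\big(y_j+\theta^{-2}\min\{y_j,\beta\}\big),
\]
where $C$ is independent of $\theta$. Note that $\min\{y_j,\beta\}\le y_j^{1-\alpha/2}\beta^{\alpha/2}$. So if $y_0\le1$ and $\beta^{\alpha/2}\le\theta^2$, then
\[
y_{j+1}\le2C^{j+1}y_j^{1+\alpha/2}.
\]
This forces $y_j\to0$, provided that $y_0$ is below a dimensional threshold. By \eqref{start}, all these conditions hold if we first choose $\theta=\theta_N$ small and then $\delta$ small. Hence $\int_{T(\theta_N,1)}g^2=0$. The set $T(\theta_N,1)$ is open and $g>0$ on it, so it is empty.
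\end{proof}

\section{A symmetrization estimate}\label{sec3}
In this section we construct cut-off functions that are much cheaper in \eqref{cac} than the usual ones. We work at a scale at which the boundary layer has width of order one. The first proposition does not use stability.

\begin{proposition}\label{cut}
Let $R>0$ and $U=\{|x'|<R+6/\eps,\ 0<d<6\}$. Let $u$ be a dilation of an admissible function to a box $Q_s$ with $s>R+6/\eps$, and put $U^-=U\cap\{v>0\}$. Then there is $\zeta\in BV_{\rm loc}(U^-)$ such that $0\le\zeta\le1$,
\[
\zeta=1\ \text{ in }U^-\cap\{|x'|\le R,\ d\le2\},\qquad\zeta=0\ \text{ in }U^-\cap\{d\ge5\},
\]
and
\[
\int_{U^-}v^2\,|D\zeta|\le13\eps\int_Uv^2\,dx .
\]
\end{proposition}
\begin{proof}
We first replace $u$ by a polynomial, so that its level sets have a simple structure.

\step{1}{Chords.}
By \eqref{hopf} and the positivity of $u$, there is $t_0>0$ such that $u_N>0$ on $\overline U\cap\{u\le2t_0\}$. Choose $d_0\in(0,1)$ with $u<t_0$ on $\overline U\cap\{d\le d_0\}$, and put $U_0=U\cap\{d>d_0\}\supset U^-$. Let $p$ run through a sequence of polynomials converging to $u$ in $C^2(\overline{U_0})$. We may assume that, in $\overline{U_0}$,
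\begin{equation}\label{pp}
p>0,\qquad p<t_0\ \text{ on }\{d=d_0\},\qquad p_N>0\ \text{ on }\{p\le t_0\}.
\end{equation}

A \emph{chord} over $(x',t)$ is a connected component $I$ of the intersection of $U_0\cap\{p>t\}$ with the vertical line through $x'$. We denote its lower endpoint by $x$ and its upper endpoint by $y$, and we define
\[
\Gamma(I):=\big(5-\eps(|x'|-R)_+-d(x)-d(y)\big)_+ .
\]
If $\Gamma(I)>0$, then $d(y)<5$, so $p(y)=t$ and $p_N(y)\le0$. By \eqref{pp}, $t>t_0$, and hence $d(x)>d_0$ and $p(x)=t$.

Choose $L$ with $|x_N|<L$ on $\overline U$, and let
\[
\mathcal C:=\{(z',p(z)):\ |z'|\le R+6/\eps,\ |z_N|\le L,\ p_N(z)=0\}.
\]
This set is compact and semialgebraic. Its fibers over $x'$ are finite, since $p(x',\cdot)$ is nonconstant by \eqref{pp}. By cell decomposition, outside a closed semialgebraic set of $x'$ of dimension at most $N-2$, the zeros of $p_N(x',\cdot)$ in $[-L,L]$ form finitely many analytic branches $z(x')$. Moreover, any two of the functions $p(z(x'))$ are locally either identical or nowhere equal.

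Thus, outside a compact set $\mathcal C_0$ with $\mathcal H^{N-1}(\mathcal C_0)=0$, the set $\mathcal C$ is locally an analytic graph $t=\tau(x')$. Differentiating $p(z(x'))=\tau(x')$, we see that on this graph
\begin{equation}\label{valley}
\nabla p(z)=(\nabla\tau(x'),0)\quad\text{if }z'=x',\ |z_N|\le L,\ p(z)=\tau(x'),\ p_N(z)=0 .
\end{equation}

\step{2}{A conservation law.}
Off $\mathcal C$, the endpoints of the chords with $\Gamma>0$ are smooth functions of $(x',t)$. For such a chord, put
\[
a=p_N(x)>0,\qquad b=-p_N(y)>0,\qquad\xi=\nabla'p(x),\qquad\eta=\nabla'p(y),
\]
\[
A^2=|\xi-\eta|^2+(a-b)^2,\qquad J=\Big(\xi-\eta,\ \tfrac12|\nabla p(x)|^2-\tfrac12|\nabla p(y)|^2\Big),
\]
where $\nabla'$ is the gradient in $x'$ and $A\ge0$. In the variables $(x',t)$ we have $\nabla x_N=(-\xi,1)/a$ and $\nabla y_N=(\eta,-1)/b$.

By the chain rule, the field $(\nabla'p,\frac12|\nabla p|^2)$, evaluated at either endpoint, has divergence
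\[
\Delta'p-\frac{\nabla'p\cdot\nabla'p_N}{p_N}+\frac{\nabla p\cdot\nabla p_N}{p_N}=\Delta p .
\]
Since $p(x)=p(y)$ and $\Delta p+f(p)\to0$ uniformly, we get
\begin{equation}\label{divJ}
\dv J=\Delta p(x)-\Delta p(y)=o(1)\qquad\text{uniformly as }p\to u .
\end{equation}
Furthermore,
\[
J\cdot\nabla x_N=\frac{a^2-b^2-|\xi-\eta|^2}{2a},\qquad J\cdot\nabla y_N=\frac{b^2-a^2-|\xi-\eta|^2}{2b}.
\]
The sum of these two terms is $-\frac12(\frac1a+\frac1b)A^2$. The function $2\varphi-\eps(|x'|-R)_+$ is $3\eps$-Lipschitz. Therefore, where $\Gamma>0$,
\begin{equation}\label{diss}
J\cdot\nabla\Gamma\ge\frac12\Big(\frac1a+\frac1b\Big)A^2-3\eps A .
\end{equation}

Consider the vector field $X(x',t)=\sum\Gamma(I)J(I)$. Here and below, sums run over the chords over $(x',t)$ with $\Gamma>0$. The field $X$ is bounded, compactly supported, and locally Lipschitz off $\mathcal C$. By the area formula,
\begin{gather*}
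\int\sum\Big(\frac1a+\frac1b\Big)dx'dt\le|U_0|,\qquad\int\sum1\,dx'dt\le\int_{U_0}|p_N|,\\
\mathcal B:=\int\sum b\,dx'dt\le\int_{U_0}(p_N)_-^2 .
\end{gather*}
In particular, the pointwise divergence of $X$ is integrable.

Next we compute the jump of $X$ across a graph $t=\tau(x')$ in $\mathcal C\setminus\mathcal C_0$. From below, the chords converge to the components $I$ of $\{p\ge\tau\}$ on the vertical segment. Components that are single points have $J=0$. From above, the chords converge to the components of $\{p>\tau\}$. Thus each nondegenerate $I$, with endpoints $x$ and $y$, splits into consecutive chords $I_1,\dots,I_l$, listed upward and separated by zeros of $p_N$.

Put $k=\frac12|\nabla p-(\nabla\tau,0)|^2$. For each of these intervals, $J\cdot(-\nabla\tau,1)$ is the value of $k$ at the lower endpoint minus its value at the upper endpoint. By \eqref{valley}, $k=0$ at the separating points. Hence the contribution of $I$ to the upward jump of $X\cdot(-\nabla\tau,1)$ is
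\begin{equation}\label{jump}
\big(\Gamma(I_1)-\Gamma(I)\big)k(x)+\big(\Gamma(I)-\Gamma(I_l)\big)k(y).
\end{equation}
Both terms are nonnegative, because $\Gamma$ is a nonincreasing function of the height of the midpoint.

Let $\mathcal J$ be the integral of \eqref{jump} with respect to $x'$, summed over all $I$ and all graphs. Put
\[
\mathcal E=\int\sum\Big(\frac1a+\frac1b\Big)A^2\,dx'dt,\qquad\mathcal I=\int\sum A\,dx'dt\le(\mathcal E\mathcal B)^{1/2}.
\]
Since $X$ is bounded and $\mathcal H^{N-1}(\mathcal C_0)=0$, the set $\mathcal C_0$ does not contribute to the distributional divergence of $X$. This divergence has total mass zero. By \eqref{divJ} and \eqref{diss},
\[
\tfrac12\mathcal E+\mathcal J\le3\eps\mathcal I+o(1)\le\tfrac14\mathcal E+9\eps^2\mathcal B+o(1).
\]
Consequently,
\begin{equation}\label{small}
\mathcal E+4\mathcal J\le36\eps^2\mathcal B+o(1),\qquad\mathcal I\le6\eps\mathcal B+o(1).
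\end{equation}

\step{3}{Construction of $\zeta$.}
Every $y\in U_0\cap\{p_N<0\}$ is the upper endpoint of a unique chord $I$ over $(y',p(y))$. Set $\zeta_p(y)=\Gamma(I)$. The map $y\mapsto(y',p(y))$ is a local diffeomorphism, with $dx'dt=b\,dy$.

Off the preimage of $\mathcal C$, the function $\zeta_p$ is locally Lipschitz. Differentiating $p(x)=p(y)$ gives $\nabla_y(x_N+y_N)=(\eta-\xi,a-b)/a$. Since $b\le a+A$, we have
\[
b|\nabla\zeta_p|\le\frac{bA}a+3\eps b\le A+\frac{A^2}a+3\eps b\qquad\text{where }\zeta_p>0 .
\]
The jumps of $\zeta_p$ lie on the hypersurfaces $p(y)=\tau(y')$, whose area element is $b^{-1}\sqrt{2k(y)}\,dy'$. The size of the jump is $\Gamma(I)-\Gamma(I_l)$, and $b\sqrt{2k(y)}\le2k(y)$. The preimage of $\mathcal C_0$ is again negligible. Thus $\zeta_p$ is locally of bounded variation, and \eqref{small} gives
\[
\int_{U_0\cap\{p_N<0\}}p_N^2\,|D\zeta_p|\le\mathcal I+\mathcal E+3\eps\mathcal B+2\mathcal J\le13\eps\int_Uv^2+o(1).
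\]

We have $\zeta_p\ge1$ if $|y'|\le R$ and $d(y)\le2$, and $\zeta_p=0$ if $d(y)\ge5$. Each compact subset of $U^-$ is eventually contained in $\{p_N<0\}$. Hence a subsequence of $\min\{\zeta_p,1\}$ converges in $L^1_{\rm loc}(U^-)$. By lower semicontinuity, the limit $\zeta$ has the required properties.
\end{proof}

The function $\zeta$ may jump, so it cannot be used in \eqref{cac}. The next proposition smooths it. This is where the $H^1$ bound on $v$ is needed.

\begin{proposition}\label{smooth}
Let $B$ be a ball of radius $1/2$. For every $\gamma>0$ there is $C_\gamma=C(N,\gamma)$ with the following property. If $v\ge0$ is Lipschitz in $B$ and $\zeta\in BV_{\rm loc}(B\cap\{v>0\})$ takes values in $[0,1]$, then there is $Z\in H^1(B)$ with $0\le Z\le1$ and
\[
\int_Bv^2\big(|\nabla Z|^2+|Z-\zeta|^2\big)\le\gamma\|v\|_{H^1(B)}^2+C_\gamma\int_{B\cap\{v>0\}}v^2|D\zeta| .
\]
\end{proposition}
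\begin{proof}
Suppose that the assertion fails for $(v_j,\zeta_j)$ with $C_\gamma=j$. We normalize $\|v_j\|_{H^1(B)}=1$. The choice $Z=0$ shows that $\int v_j^2|D\zeta_j|\le1/j$. We may assume that $v_j\to v$ in $L^2(B)$ and almost everywhere.

Fix $\mu>0$ with $5\mu^2<\gamma$. Using a logarithmic cut-off, choose $\chi\in C^1_c((0,\infty))$ such that
\[
0\le\chi\le1,\qquad s|\chi'(s)|\le\mu,\qquad\int_Bv^2\big(1-\chi(v)^2\big)^2\le\mu^2 .
\]
The functions $w_j=\zeta_j\chi(v_j)$, extended by zero, satisfy
\[
Dw_j=\zeta_j\chi'(v_j)\nabla v_j+\chi(v_j)D\zeta_j .
\]
The first term is bounded in $L^2(B)$, and the total variation of the second tends to zero. Along a subsequence, therefore, $w_j\to w$ in $L^2(B)$. Here $0\le w\le1$, $w\in H^1(B)$, and $\nabla w$ is the weak limit of $\zeta_j\chi'(v_j)\nabla v_j$. Since $v_j\chi(v_j)\to v\chi(v)$ boundedly almost everywhere, weak lower semicontinuity gives $\int_Bv^2\chi(v)^2|\nabla w|^2\le\mu^2$.

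Let $Z_j=w\chi(v_j)$. By dominated convergence, $\limsup\int_Bv_j^2|\nabla Z_j|^2\le4\mu^2$. The identity
\[
Z_j-\zeta_j=\chi(v_j)(w-w_j)+\zeta_j\big(\chi(v_j)^2-1\big)
\]
gives $\limsup\int_Bv_j^2|Z_j-\zeta_j|^2\le\mu^2$. Thus $Z_j$ satisfies the desired inequality for large $j$, a contradiction.
\end{proof}

\section{An iteration argument}\label{sec4}
We now combine the previous two sections to prove the local form of Theorem \ref{main}.

\begin{theorem}\label{local}
Let $N\ge2$. There are positive constants $\eps_N$, $r_N$, and $C$, depending only on $N$, such that if $|\nabla\varphi|\le\eps_N$ and $u$ is admissible, then
\[
u_N\ge\theta_N|\nabla u|\qquad\text{and}\qquad u+f(u)\le CM\qquad\text{in }Q_{r_N}.
\]
\end{theorem}
\begin{proof}
Let $K$ be as in \eqref{chain}, and define
\[
E(\rho,R):=\int_{\{|x'|<R,\ 0<d<\rho\}}|\D v|^2\,dx .
\]

\step{1}{Decay of the energy.}
We claim that, if $\eps=\eps_N$ is small enough, then
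\begin{equation}\label{decay}
E\Big(\frac\rho{12},R-\frac\rho\eps\Big)\le12^{-2K-N}E(\rho,R)\qquad\text{for }0<\frac\rho\eps<R\le1 .
\end{equation}
After dilating $u$ and $\Phi$ and renaming $R$, we have to prove
\begin{equation}\label{decay2}
E(1,R)\le12^{-2K-N}E(12,R+12/\eps).
\end{equation}

Let $U=\{|x'|<R+7/\eps,\ 0<d<6\}$. We cover $U$ by boxes $Q_6(z)$, with $|z|<R+7/\eps$, such that the boxes $Q_{12}(z)$ have bounded overlap. The dilated solution is defined in each $Q_{60}(z)$. Summing Proposition \ref{crit}(iii) over these boxes, we get
\begin{equation}\label{hardy}
\int_Uv^2+\int_{U\cap\{d>1\}}|\nabla v|^2\le CE(12,R+12/\eps).
\end{equation}

Let $\zeta$ be given by Proposition \ref{cut}, with $R+1/\eps$ in place of $R$. Let
\[
W=\{|x'|\le R+1/\eps,\ 0<d<6\},\qquad W_0=W\cap\{2\le d\le5\}.
\]
Choose balls $B^i$ of radius $1/2$, centered on $W_0$ and with bounded overlap. Choose nonnegative $\chi_i\in C_c^\infty(B^i)$ with $|\nabla\chi_i|\le C$, such that $\chi=\sum\chi_i$ is at most $1$ and equals $1$ near $W_0$. Note that $B^i\subset U\cap\{d>1\}$.

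Given $\gamma>0$, let $Z_i$ be the function provided by Proposition \ref{smooth} in $B^i$. Define
\[
Z:=\sum_i\chi_iZ_i+(1-\chi)1_{\{d<2\}}\qquad\text{in }W .
\]
This function is bounded and of class $H^1$. It equals $1$ for $d\le1$ and vanishes near $d=6$. Since $\zeta=1_{\{d<2\}}$ in $(W\setminus W_0)\cap\{v>0\}$, we have
\[
\nabla Z=\sum_i\big(\chi_i\nabla Z_i+(Z_i-\zeta)\nabla\chi_i\big)\qquad\text{in }W\cap\{v>0\}.
\]

We apply \eqref{cac} with $\eta=Z\,(1-\eps(|x'|-R)_+)_+$, extended by zero outside $W$. By Propositions \ref{cut} and \ref{smooth} and by \eqref{hardy},
\begin{align*}
E(1,R)&\le C\sum_i\int_{B^i}v^2\big(|\nabla Z_i|^2+|Z_i-\zeta|^2\big)+C\eps^2\int_Uv^2\\
&\le C\big(\gamma+C_\gamma\eps+\eps^2\big)E(12,R+12/\eps).
\end{align*}
Here $C$ depends only on $N$. Choosing first $\gamma$ and then $\eps$ small, we obtain \eqref{decay2}.

\step{2}{Monotonicity.}
Let $\rho_j=12^{-j}\eps/4$, $R_0=1$, and $R_{j+1}=R_j-\rho_j/\eps$. Then $R_j>1/2$ for all $j$. By \eqref{cac} and Proposition \ref{crit}(i), $E(\rho_0,1)\le CM^2$. Iterating \eqref{decay} and using \eqref{chain}, we find
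\[
\int_{Q_{\rho_j}}|\D v|^2\le C\rho_j^{2K+N}M^2\le C\rho_j^N\,M_{\rho_j/2}(0)^2 .
\]
At scale $r$, the hypothesis of Proposition \ref{crit}(ii) reads
\[
\int_{Q_{2r}}|\D v|^2\le\delta r^{N-4}M_r(0)^2 .
\]
It holds for $r=\rho_j/2$ with some $j=j(N)$. Hence $u_N\ge\theta_N|\nabla u|$ in $Q_r$.

\step{3}{The pointwise bound.}
In $Q_r$, the function $u$ is nondecreasing in every direction $e$ with $|e-e_N|\le\theta_N$. Let $r_N=\theta_Nr/20$ and $B=B_{r_N}(re_N/2)$. Every segment from $Q_{r_N}$ to $B$ lies in $Q_r$ and has such a direction. Since $f$ is nondecreasing, for $x\in Q_{r_N}$ we obtain
\[
u(x)+f(u(x))\le\frac1{|B|}\int_B\big(u+|\Delta u|\big)\le CM ,
\]
by \eqref{wh} and \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{liouville}]
In both statements we may assume $u>0$, by the strong maximum principle.

For Theorem \ref{main}, use the coordinates associated with a boundary point. Then $Q_{10r}\subset B_{20r}$, and $u(r\,\cdot)$ is admissible with nonlinearity $r^2f$. The number $M_r(0)$ is at most the mean of $u$ over $B_{r/8}(re_N)$, and this ball lies at distance more than $r/2$ from $\partial\Omega$. The estimate follows by applying Theorem \ref{local} at each boundary point.

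For Corollary \ref{liouville}, comparison with a radial harmonic function in the annulus $B_r(re_N)\setminus B_{r/8}(re_N)$ gives $M_r(0)\le Cr\,u(e_N)$ for $r\ge2$. By Theorem \ref{local}, $f(u)\le Cu(e_N)/r$ in $Q_{r_Nr}$. Letting $r\to\infty$, we see that $u$ is harmonic. A positive harmonic function in $\R^N_+$ that vanishes continuously on the boundary is a multiple of $x_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
Let $\lambda^*/2\le\lambda<\lambda^*$. For a ball $B\Subset\Omega$, we test \eqref{gelfand} with the first Dirichlet eigenfunction of $B$ and use the superlinearity of $f$. This bounds $u_\lambda$ in $L^1_{\rm loc}(\Omega)$, uniformly in $\lambda$.

\step{1}{Approximation.}
Taking superlevel sets of mollifications of a $C^1$ defining function of $\Omega$, we find smooth domains $\Omega_j\uparrow\Omega$ that are $(\eps_N,r)$-flat with $r$ independent of $j$. We also take smooth, positive, nondecreasing functions $f_j\uparrow f$.

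The function $u_\lambda$ is a bounded supersolution of \eqref{gelfand} with $(\Omega_j,f_j)$ in place of $(\Omega,f)$. Hence that problem has a minimal solution $u_{\lambda,j}\le u_\lambda$, which is smooth and stable. These solutions increase with $j$ to a solution of \eqref{gelfand}. By minimality, the limit is $u_\lambda$.

We apply Theorem \ref{main} and Proposition \ref{H2} to $u_{\lambda,j}$, and let $j\to\infty$ and $\lambda\uparrow\lambda^*$. It follows that $u:=u^*$ is bounded near $\partial\Omega$, that $f(u)\in L^2(\Omega)$, and that $u\in H^2_{\rm loc}(\Omega)$ solves $-\Delta u=\lambda^*f(u)$. If $N\le9$, Theorem \ref{cfrs} gives in addition $u\in L^\infty(\Omega)$.

\step{2}{The set $\Sigma$ is closed.}
Let $\bar u(x,r)$ be the mean of $u$ over $B_r(x)$, and let $\omega(x,r)$ be the mean of $|u-\bar u(x,r)|$ over the same ball. As an increasing limit of superharmonic functions, $u$ is superharmonic. Hence $\bar u(x,r)\to u(x)$ as $r\to0$ for every $x$, and $\omega(x,r)\to0$ if $u(x)<\infty$.

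Let $x_0\in\Omega\setminus\Sigma$ and $t=u(x_0)+1$. Suppose that $B_r(x)\Subset\Omega$ and $\bar u(x,r)\le t$. We apply Theorem \ref{cfrs} to $u_{\lambda,j}-\bar u(x,r)$, pass to the limit, and use Poincar\'e's inequality. This gives
\[
\int_{B_{r/2}(x)}\big(|\nabla u|^2+r^{-2}(u-t)_+^2\big)\le Cr^{N-2}\omega(x,r)^2 .
\]
Now we test the equation with $(u-t)_+$ times a cut-off function. Since $f(u)\le f(t+1)+f(u)(u-t)_+$, we obtain
\[
r^{2-N}\int_{B_{r/4}(x)}|\Delta u|\le C\big(\omega(x,r)^2+\lambda^*f(t+1)r^2\big).
\]
Comparing $u$ with its harmonic replacement in $B_{r/4}(x)$, we get, for $\rho\le1/8$,
\[
\omega(x,\rho r)\le C\rho\,\omega(x,r)+C\rho^{-N}\big(\omega(x,r)^2+\lambda^*f(t+1)r^2\big).
\]
We fix a small $\rho=\rho(N)$. If $\omega(x,r)+r$ is small enough, then
\begin{gather*}
\omega(x,\rho r)+\rho r\le\tfrac12\big(\omega(x,r)+r\big),\\
|\bar u(x,\rho r)-\bar u(x,r)|\le\rho^{-N}\omega(x,r).
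\end{gather*}

For a sufficiently small $r$ and all $x$ near $x_0$, the quantity $\omega(x,r)+r$ is as small as we wish, and $\bar u(x,r)\le t-1/2$. By induction, $\bar u(x,\rho^kr)\le t$ for all $k$. Hence $u\le t$ near $x_0$. Thus $\Sigma$ is closed in $\Omega$, and it is compact by Step 1. Elliptic regularity gives $u\in C^2(\Omega\setminus\Sigma)$.

\step{3}{The dimension of $\Sigma$.}
Let $N\ge10$ and $N-4<s<N$. Locally, $u$ is the sum of a harmonic function and the Newtonian potential of $\lambda^*f(u)$. By the Cauchy--Schwarz inequality on dyadic annuli, this potential is finite at every point $x$ with
\[
\limsup_{r\to0}\,r^{-s}\int_{B_r(x)}f(u)^2<\infty .
\]
Since $f(u)^2\in L^1(\Omega)$, this condition holds for $\mathcal H^s$-almost every $x$ (see \cite[Section 2.4.3]{EG}). Therefore $\mathcal H^s(\Sigma)=0$.
\end{proof}

\end{document}
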